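# The classification of hypertoric varieties and of their crepant models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the normal complex varieties of dimension 2n that are proper over an affine variety, are symplectic on their smooth locus, and carry an effective Hamiltonian action of an n-dimensional torus. The conical case is the conjecture of Arbo and Proudfoot that every hypertoric variety comes from a zonotopal tiling. As a consequence we determine all proper crepant models of a toric hyperkähler variety, and in particular all of its Q-factorial terminalizations, projective or not.

## 1. Introduction

We work over $\mathbb C$. Let $T$ be a torus of dimension $n\ge1$, with character lattice $M$, cocharacter lattice $N$ and Lie algebra $\mathfrak t$. Elements of $N$ are regarded as linear functions on $\mathfrak t^*$.

An **MF variety** (multiplicity-free variety) is a normal irreducible variety $Y$ of dimension $2n$ equipped with:

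- an algebraic symplectic form $\omega$ on $Y_{\rm reg}$;
- an effective $T$-action preserving $\omega$;
- an invariant morphism $\mu:Y\to\mathfrak t^*$ with $\iota_\xi\omega=-d\langle\mu,\xi\rangle$ for all $\xi\in\mathfrak t$.

We do not assume that $Y$ has symplectic singularities in the sense of [Be]. An affine MF variety is **conical of weight $\ell$** if it has a $\mathbb C^*$-action that commutes with $T$, grades the coordinate ring positively, and gives $\omega$ weight $\ell$.

Let $\mathbf b=(b_1,\dots,b_r)$ be nonzero vectors in $N$ spanning $N_{\mathbb R}$. Let $H$ be the kernel, possibly disconnected, of the induced map $(\mathbb C^*)^r\to T$. The **toric hyperkähler variety** $Y(\mathbf b)$ is the Hamiltonian reduction of $(\mathbb C^{2r},\sum dw_e\wedge dz_e)$ by $H$ at level $0$. If the $b_e$ generate $N$, this is the variety $Y(A,0)$ of [N1], and the $b_e$ are the rows of the Gale dual matrix $B$.

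The *primitivization* $\mathbf b^\sharp$ replaces each vector $la$, with $a$ primitive and $l>0$, by $l$ copies of $a$. A family is *unimodular* if each linearly independent subfamily extends to a basis of $N$.

A *lattice zonotope* is a polytope $v_0+\sum_{j\geq 1}[0,1]v_j$ with all $v_j\in N$. It is a *parallelepiped* if $v_1,v_2,\dots$ can be chosen linearly independent, and a *cube* if they can be chosen to extend to a basis of $N$. A **tiling** of a lattice zonotope $Z$ is a finite polyhedral complex of lattice zonotopes with union $Z$. Put $Z(\mathbf b)=\sum[0,1]b_e$.

A **crepant model** of $X$ is a proper birational morphism $\pi:Y\to X$, with $Y$ a normal algebraic space and $K_Y=\pi^*K_X$. Models are taken up to isomorphism over $X$.

### Previously known results

- Namikawa [N1, Theorem 11] proved that $Y(A,0)\cong Y(A^\sharp,0)$, where $A^\sharp$ corresponds to $\mathbf b^\sharp$, and that a generic GIT quotient $Y(A^\sharp,\alpha)$ is a $\mathbb Q$-factorial terminalization. He deduced that a *projective* crepant resolution exists if and only if $\mathbf b^\sharp$ is unimodular [N1, Corollary 13].

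- Arbo and Proudfoot [AP] define a **$T$-hypertoric variety** to be an MF variety $Y$ with symplectic singularities and a commuting $\mathbb C^*$-action such that $\omega$ has weight 2, $\mathbb C[Y]$ is finitely generated and positively graded, and $Y\to\operatorname{Spec}\mathbb C[Y]$ is proper and an isomorphism over the smooth locus. They constructed such a variety $Y(\mathcal T)$ from each zonotopal tiling, including non-projective examples. They conjectured that there are no others [AP, Conjecture 5.8].

- The strongest results on this conjecture that I know are due to Namikawa. He treats affine conical varieties *that admit a projective symplectic resolution*. He identifies them with unimodular $Y(A,0)$, analytically in [N2] and, for weight 2, algebraically in [N3]. According to [N3], Hubbard has announced the latter theorem with a proof using Cox rings. The introduction of [N2] notes that the case without a resolution needs a different approach.

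- Without a conical action, Losev [Lo] classified the *smooth* Stein analogues of affine MF varieties. Bielawski and Foscolo [BF] classified, by multiarrangements, the affine examples that are given as torus reductions.

### New results

**Theorem A.**

1. *Every affine conical MF variety, of any weight, is $T$-equivariantly and symplectically isomorphic, as an algebraic variety, to $Y(\mathbf a)$ for a spanning family $\mathbf a$ of primitive vectors.*
2. *The Arbo–Proudfoot conjecture holds over $\mathbb C$: every $T$-hypertoric variety is isomorphic, as a Poisson $T\times\mathbb C^*$-variety, to some $Y(\mathcal T)$.*

We deduce this from a classification that needs no conical action. From each pair $\pm a$ of primitive vectors of $N$, choose one and call it *positive*. A **datum** $(S,\nu,D,P)$ consists of the following.

- An étale morphism $\nu:S\to\mathfrak t^*$ from an irreducible affine variety.
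- A finite sum $D=\sum_{i\in I}k_iD_i$ of distinct walls, with integers $k_i\geq1$. A *wall* $D_i$ is a connected component of a level set of $\langle\nu,a_i\rangle$, for a positive primitive vector $a_i\in N$.
- A $T$-torsor $P\to S$ with an invariant symplectic form $\omega_P$ whose moment map is $\nu$.

Let $L_m$ be the line bundle on $S$ of functions of weight $m$ on $P$. Define

$$X(S,\nu,D,P)=\operatorname{Spec}\bigoplus_{m\in M}\Gamma\Big(S,\;L_m\big(\textstyle\sum_i k_i\min(0,\langle m,a_i\rangle)\,D_i\big)\Big).$$

**Theorem B.** *The form $\omega_P$ makes $X(S,\nu,D,P)$ an affine MF variety. This construction is a bijection between isomorphism classes of data and of affine MF varieties. Every MF variety has symplectic singularities.*

For $s\in S$ put
$$I_s=\{i:s\in D_i\},\qquad Z_s=\sum_{i\in I_s}[0,k_i]a_i.$$
The *flat* $W(s)$ is the connected component of $\bigcap_{i\in I_s}D_i$ containing $s$, with $W(s)=S$ if $I_s=\emptyset$. There are finitely many flats, and they are smooth and irreducible.

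If $s\in W(s')$, then $I_{s'}$ consists of those $i\in I_s$ for which $a_i$ lies in the span of $Z_{s'}$. Hence some faces of $Z_s$ are translates $Z_{s'}+v$. A family of tilings $\mathcal T_s$ of $Z_s$, for $s\in S$, is a **compatible system** if, for all such $s,s'$ and all such faces, $\mathcal T_s$ restricts to $\mathcal T_{s'}+v$. This is a finite amount of data, since $\mathcal T_s$ then depends only on $W(s)$.

**Theorem C.** *The MF varieties that are proper over an affine variety are exactly the crepant models of affine MF varieties. For $X=X(S,\nu,D,P)$ the following hold.*

1. *Every crepant model of $X$ is a variety. The crepant models are in bijection with the compatible systems of tilings.*
2. *A model is terminal if and only if all edges of its tilings are primitive. It is $\mathbb Q$-factorial if and only if all tiles are parallelepipeds. It is smooth if and only if all tiles are cubes. Every $\mathbb Q$-factorial terminal model has only finite abelian quotient singularities.*
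3. *The following are equivalent:*
   - *$X$ has a proper crepant resolution;*
   - *$X$ has a projective crepant resolution;*
   - *every $\mathbb Q$-factorial terminal model is smooth;*
   - *$(a_i)_{i\in I_s}$ is unimodular for every $s$.*

For the varieties studied in [N1], this gives the following strengthening of Theorem 11 and Corollary 13 there.

**Corollary D.** *The crepant models of $Y(\mathbf b)$ are in bijection with the tilings of $Z(\mathbf b)$. The $\mathbb Q$-factorial terminal models correspond to the tilings by parallelepipeds with primitive edges. If $\mathbf b^\sharp$ is unimodular, all of these are smooth. Otherwise $Y(\mathbf b)$ has no proper crepant resolution, even among algebraic spaces.*

For example, take $n=2$ and $b_j=(1,j)$ for $1\le j\le r$. The $\mathbb Q$-factorial terminal models are counted exactly by the rhombic tilings of a $2r$-gon, of which there are $2^{\Theta(r^2)}$ [Kn]. The construction of [N1] gives at most $2^{O(r\log r)}$ of them, because $Y(A,\alpha)$ depends only on a chamber of an arrangement of at most $\binom r3$ hyperplanes in $\mathbb R^{r-2}$.

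### Results used

From [AP] we use their existence theorem, stated in §4.3, and the fact that $Y(\mathbf a)$ is normal with symplectic singularities when $\mathbf a$ is primitive and spanning. We also use the following.

- A normal $T$-variety is covered by invariant affine open sets [Su]. Every point of a separated finite type algebraic space with a $T$-action has an equivariant affine étale neighbourhood [AHR, Theorem 4.1].
- A variety with symplectic singularities is terminal if and only if its singular locus has codimension at least 4 [N0]. It has a projective $\mathbb Q$-factorial terminal crepant model [BCHM, Corollary 1.4.3].
- For primitive $\mathbf a$, if $Z(\mathbf a)$ has a tiling by cubes, then $\mathbf a$ is unimodular ([Sh]; see [AP, §2]).

Describing a torus action by polyhedra attached to divisors of the quotient is the idea of Altmann and Hausen [AH], although we argue directly. Our datum is modelled on Losev's invariants [Lo]. The algebras of §2 are the abelian Coulomb branch algebras of [BFN, §4].

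## 2. Local models

### 2.1. Frames

A function $f$ has weight $m$ if $f(tx)=m(t)f(x)$. A **frame** on a $T$-variety $V$ is a homomorphism $M\to\mathbb C(V)^\times$, $m\mapsto\chi^m$, with $\chi^m$ of weight $m$.

Given an invariant map $\nu:V\to\mathfrak t^*$ and dual bases $(e_j)$ of $N$ and $(e_j^*)$ of $M$, put
$$\Omega_\chi=\sum_j d\langle\nu,e_j\rangle\wedge d\log\chi^{e_j^*}.$$
This rational form is closed and invariant, and $\iota_\xi\Omega_\chi=-d\langle\nu,\xi\rangle$. If $f$ is a nonzero invariant rational function, $u\in N$, and $\tilde\chi^m=\chi^mf^{-\langle m,u\rangle}$, then
$$\Omega_{\tilde\chi}=\Omega_\chi-d\langle\nu,u\rangle\wedge\frac{df}{f}.\tag{1}$$

A local trivialization of the torsor $P$ of a datum is a frame. In it, $\omega_P-\Omega_\chi$ is invariant and is killed by every $\iota_\xi$. So $\omega_P=\Omega_\chi+\beta$ for a closed 2-form $\beta$ on the base. For any 2-form $\beta$ on the base,
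$$(\Omega_\chi+\beta)^n=\Omega_\chi^n.\tag{2}$$

### 2.2. The coordinate ring of $Y(\mathbf b)$

The ring $\mathbb C[z,w]$ is free over $\mathbb C[z_1w_1,\dots,z_rw_r]$, with basis $z^{\lambda_+}w^{\lambda_-}$ for $\lambda\in\mathbb Z^r$. Here $\lambda_\pm$ are the positive and negative parts of $\lambda$.

Imposing the moment map equations for $H$ is the base change $z_ew_e\mapsto b_e\in\mathbb C[\mathfrak t^*]$. A basis element is $H$-invariant exactly when $\lambda=(\langle m,b_e\rangle)_e$ for some $m\in M$. Writing $\chi^m=\prod z_e^{\langle m,b_e\rangle}$, we obtain
$$\mathbb C[Y(\mathbf b)]=\bigoplus_{m\in M}\mathbb C[\mathfrak t^*]\;\chi^m\prod_e b_e^{\max(0,-\langle m,b_e\rangle)}.\tag{3}$$
The reduced symplectic form is $\sum d(z_ew_e)\wedge d\log z_e=\Omega_\chi$.

Replacing $\mathbf b$ by $\mathbf b^\sharp$ changes the generators in (3) only by scalars. Hence $Y(\mathbf b)=Y(\mathbf b^\sharp)$, which recovers [N1, Theorem 11(1)]. The substitution $(z_e,w_e)\mapsto(w_e,-z_e)$ changes the sign of $b_e$. So we may always assume that the vectors are primitive and positive.

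### 2.3. Boxes

Fix a datum and a point $s\in S$. The vectors $a_i$, for $i\in I_s$, are pairwise non-parallel, because a wall through $s$ is determined by its normal vector. Put $f_i=\langle\nu-\nu(s),a_i\rangle$.

An affine open neighbourhood of $s$ is **small** if $P$ is trivial on it, it meets only those $D_i$ with $i\in I_s$, and $D_i=\operatorname{div}f_i$ on it. Such neighbourhoods form a basis at $s$. Replace $S$ by one of them, and let $\chi$ trivialize $P$.

A **box** is a product $c=\prod_{i\in I_s}c_i$ of compact intervals with integer endpoints. The intervals may be points. Define $p:\mathbb R^{I_s}\to N_{\mathbb R}$ by $p((j_i))=\sum j_ia_i$, and put $F(c)=p(c)$. Set
$$r_m^c=\chi^m\prod_{i\in I_s}f_i^{-\min_{j\in c_i}j\langle m,a_i\rangle},\qquad X(c)=\operatorname{Spec}\bigoplus_m\mathbb C[S]\,r_m^c.$$
Then
$$r^c_m\,r^c_{m'}=r^c_{m+m'}\prod_i f_i^{\epsilon_i},\qquad \epsilon_i\geq 0,\tag{4}$$
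where $\epsilon_i>0$ exactly when $c_i$ is not a point and $\langle m,a_i\rangle\langle m',a_i\rangle<0$.

Every $X(c)$ equals $P$ over $S\setminus D$, so these varieties are canonically birational. For the box $Q_s=\prod[0,k_i]$ we have $X(Q_s)=X(S,\nu,D,P)$.

**Lemma 2.1.** *Let $\mathbf a$ be the family in which $a_i$ occurs as many times as the length of $c_i$. Split $T=T'\times T''$, where $\mathbf a$ spans the Lie algebra of $T'$. Then $X(c)$ is the base change of $Y(\mathbf a)\times T^*T''\to\mathfrak t^*$ along the étale map $\nu-\nu(s)$. With the form $\omega_P$, it is an affine MF variety with symplectic singularities.*

If $\mathbf a$ is empty, $Y(\mathbf a)$ means a point.

*Proof.* Let $j_i$ be the left endpoint of $c_i$, and pass to the frame $\chi^m\prod f_i^{-j_i\langle m,a_i\rangle}$. Since $d\langle\nu,a_i\rangle=df_i$, formula (1) shows that $\Omega_\chi$ does not change. In the new frame all left endpoints are $0$, and the first assertion follows from (3).

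Thus $(X(c),\Omega_\chi)$ is normal and has symplectic singularities. The form $\beta=\omega_P-\Omega_\chi$ is pulled back from the smooth variety $S$, so it is regular on any resolution. By (2), $\omega_P$ is nondegenerate on the smooth locus. ∎

For a face $G$ of $F(c)$, let $\sigma_G\subset M_{\mathbb R}$ be the cone of linear functions whose minimum on $F(c)$ is attained on all of $G$. These cones form the fan cut out by the hyperplanes $a_i^\perp$ for which $c_i$ is not a point. The set $c^G=c\cap p^{-1}(G)$ is a box, and $F(c^G)=G$.

**Lemma 2.2.** *The $T$-orbits in the fibre of $X(c)$ over $s$ are the sets*
$$O_G=\{x:\ r^c_m(x)\ne0\iff m\in\sigma_G\},$$
*where $G$ runs over the faces of $F(c)$. We have $\dim O_G=n-\dim G$, and the unique closed orbit is $O(c):=O_{F(c)}$. Moreover, $X(c^G)$ is an open subset of $X(c)$, and $O(c^G)=O_G$.*

*Proof.* By (4), on the fibre we have $r_mr_{m'}=r_{m+m'}$ if $m$ and $m'$ lie in a common cone of the fan, and $r_mr_{m'}=0$ otherwise. So for a point $x$ of the fibre, $\{m:r_m(x)\neq0\}$ lies in one cone and is the set of lattice points of a face of that cone.

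A point of the fibre is therefore the same as a cone $\sigma_G$ together with a homomorphism $M\cap\operatorname{span}\sigma_G\to\mathbb C^*$. This gives the orbits and their dimensions. A fibre of an affine quotient has a unique closed orbit, and it is the one of least dimension.

Take $m\in M$ in the relative interior of $\sigma_G$. Then $c^G$ is obtained by replacing $c_i$ with its left endpoint when $\langle m,a_i\rangle>0$, and with its right endpoint when $\langle m,a_i\rangle<0$. Hence $r^{c^G}_{\pm m}=(r^c_m)^{\pm1}$, and
$$r^{c^G}_{m'}=r^c_{m'+jm}\big/(r_m^c)^j\qquad\text{for } j\gg0.$$
So $X(c^G)=\{r_m^c\ne0\}$. Its orbit of least dimension over $s$ is $O_G$. ∎

## 3. Affine MF varieties

The classification rests on the following observation.

**Lemma 3.1.** *Let $Y$ be an MF variety, and let $Y^\circ$ be the set of smooth points with trivial stabilizer.*

1. *$Y^\circ$ is open, its complement has codimension at least 2, and $\mu$ is smooth on $Y^\circ$.*
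2. *Every invariant prime divisor $E$ satisfies $\dim\overline{\mu(E)}=n-1$.*
3. *For every semi-invariant rational function $f$, there is a nonzero $h\in\mathbb C[\mathfrak t^*]$ such that $f\cdot\mu^*h$ is regular.*

*Proof.* (1) By Sumihiro's theorem, only finitely many subgroups occur as stabilizers. For $1\neq t\in T$, the fixed locus of $t$ in $Y_{\rm reg}$ is a proper smooth closed subset. Its tangent space at a point is the fixed space of a semisimple symplectic linear map, and so has even codimension. This proves the first two assertions. The moment map equation shows that $d\mu_y$ is surjective whenever $\mathfrak t\to T_yY$ is injective.

(2) The divisor $E$ meets $Y^\circ$. The nonempty fibres of $\mu$ on $E\cap Y^\circ$ have dimension at most $n$ by (1). They have dimension at least $n$ because they are unions of free orbits.

(3) The polar divisor of $f$ is invariant. By (2), some nonzero polynomial vanishes on its image under $\mu$. Take a high power of this polynomial and use normality. ∎

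Now let $X$ be an affine MF variety. Write $\mathbb C[X]=\bigoplus R_m$, put $S=\operatorname{Spec}R_0$, and factor $\mu$ as
$$X\xrightarrow{\ \rho\ }S\xrightarrow{\ \nu\ }\mathfrak t^*.$$
The variety $S$ is normal and $\rho$ is surjective. Lemma 3.1(3) gives $\mathbb C(X)^T=\mathbb C(S)$.

Since the action is effective, the weights of $\mathbb C[X]$ generate $M$, so a frame $\chi$ exists. The rational functions of weight $m$ are $\mathbb C(S)\chi^m$. Hence $(\chi,\rho):X\dashrightarrow T\times S$ is birational, and $\dim S=n$.

**Proposition 3.2.** *Let $\chi$ be any frame on $X$.*

1. *Every invariant prime divisor $E\subset X$ dominates a prime divisor $\Delta\subset S$, and every prime divisor of $S$ arises in this way. There is $u_E\in N$ such that*
$$\operatorname{ord}_E(g\chi^m)=\operatorname{ord}_\Delta g+\langle m,u_E\rangle\qquad\text{for all } g\in\mathbb C(S)^\times,\ m\in M.$$
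2. *The variety $S$ is smooth and $\nu$ is étale.*
3. *Let $f$ be a uniformizer along $\Delta$, and put $\chi_E^m=\chi^mf^{-\langle m,u_E\rangle}$. Then $\omega=\Omega_{\chi_E}+\rho^*\beta_E$, where $\beta_E$ is a rational 2-form on $S$ that is regular at the generic point of $\Delta$.*
4. *If $E$ and $E'$ dominate the same $\Delta$, then $\langle\nu,u_E-u_{E'}\rangle$ is constant on $\Delta$.*

*Proof.* (1) The image $\rho(E)$ has dimension at least $n-1$ by Lemma 3.1(2). It has dimension at most $n-1$ because the general orbit in $E$ has dimension $n$.

Conversely, near a general point, a prime divisor $\Delta$ is cut out by one equation. There its preimage is a union of invariant divisors. Since $\rho$ is surjective, one of them dominates $\Delta$.

Let $x\in E$ be general. Then $x\in X^\circ$, and $\rho(x)\in S_{\rm reg}$ because $S$ is normal. The composite $d\mu_x=d\nu\circ d\rho_x$ is surjective, and $\dim S=n$. So $\nu$ is étale at $\rho(x)$ and $\rho$ is smooth at $x$. In particular, $\operatorname{ord}_E$ restricts to $\operatorname{ord}_\Delta$. Define $u_E$ by $\langle m,u_E\rangle=\operatorname{ord}_E\chi^m$.

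(2) We have just shown that $\nu=(\nu_1,\dots,\nu_n)$ is étale outside a set of codimension at least 2. By normality, the coordinate vector fields of $\mathfrak t^*$ lift to derivations $\partial_1,\dots,\partial_n$ of $R_0$ with $\partial_j\nu_l=\delta_{jl}$.

In characteristic zero, every derivation preserves the ideal of each component $V$ of the singular locus [Se]. The $\partial_j$ would therefore induce $n$ linearly independent derivations of $\mathbb C(V)$. This is impossible because $\dim V<n$. So $S$ is smooth, and the relations $\partial_j\nu_l=\delta_{jl}$ show that $\nu$ is étale.

(3) The form $\omega-\Omega_{\chi_E}$ is invariant and is killed by every $\iota_\xi$. Since $X$ is equivariantly birational to $T\times S$, it is the pullback of a rational form $\beta_E$ on $S$. This pullback is regular at a general point $x\in E$, where $\rho$ is smooth. So $\beta_E$ is regular at $\rho(x)$.

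(4) By formula (1),
$$\beta_E-\beta_{E'}=d\langle\nu,u_E-u_{E'}\rangle\wedge\frac{df}f.$$
The left side has no pole along $\Delta$. Hence $d\langle\nu,u_E-u_{E'}\rangle$ restricts to zero on $\Delta$. ∎

**Proof of Theorem B.** By Lemma 2.1, applied locally on $S$, every datum gives an affine MF variety with symplectic singularities.

Conversely, let $X$ be an affine MF variety, and fix a prime divisor $\Delta\subset S$. The image $\nu(\Delta)$ has dimension $n-1$, so it lies in at most one affine hyperplane. By Proposition 3.2(4), the convex hull of the points $u_E$, for $E$ over $\Delta$, is therefore of one of two kinds:

- a single point $u_\Delta$, in which case we put $k_\Delta=0$;
- a segment $u_\Delta+[0,k_\Delta]a_\Delta$, where $k_\Delta$ is a positive integer and $\Delta$ is a wall with positive primitive normal $a_\Delta$.

Only finitely many $u_E$ are nonzero. So we may define
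$$D=\sum_\Delta k_\Delta\Delta,\qquad L_m=\mathcal O_S\Big(\sum_\Delta\langle m,u_\Delta\rangle\Delta\Big)\chi^m,\qquad P=\operatorname{Spec}_S\bigoplus_mL_m.$$
Then $P$ is a $T$-torsor birational to $X$.

Near the generic point of $\Delta$, the torsor $P$ is trivialized by $\chi_E$, for any $E$ over $\Delta$ with $u_E=u_\Delta$. By Proposition 3.2(3), $\omega$ has no pole along any invariant divisor of $P$. Its polar divisor is invariant, so $\omega$ is regular on $P$. It is nondegenerate by formula (2). Thus $(S,\nu,D,P)$ is a datum.

By normality, $g\chi^m$ lies in $R_m$ exactly when $\operatorname{ord}_E(g\chi^m)\ge0$ for all invariant $E$. This says that
$$\operatorname{ord}_\Delta g+\langle m,u_\Delta\rangle+k_\Delta\min(0,\langle m,a_\Delta\rangle)\ge0\qquad\text{for all }\Delta,$$
where the last term is omitted if $k_\Delta=0$. Hence $X=X(S,\nu,D,P)$.

Inequalities of the same form describe the variety attached to any datum, in any frame. They show that the modules $R_m$ determine the support function of each segment, and hence determine $u_\Delta$ and $k_\Delta$. So $D$ and the sheaves $L_m\subset\mathbb C(X)$ depend only on the $T$-variety $X$. The map $\nu$ and the form $\omega_P$ are determined by $\mu$ and $\omega$. This proves the bijection.

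Finally, every MF variety is covered by affine MF varieties [Su], so it has symplectic singularities. ∎

**Proof of Theorem A(1).** Let $X$ be conical of weight $\ell$. Each $d\langle\mu,\xi\rangle$ has weight $\ell$. After subtracting a constant, $\mu$ is therefore homogeneous of degree $\ell$. Since $\mu$ is not constant, $\ell>0$.

The equivariant map $\nu$ is étale at the vertex of the cone $S$. By the graded Nakayama lemma, $\nu^*:\mathbb C[\mathfrak t^*]\to R_0$ is surjective. It is also injective, so $S=\mathfrak t^*$.

The divisor $D$ and the sheaves $L_m$ depend only on the $T$-variety $X$, so they are $\mathbb C^*$-stable. Thus each $D_i$ is the linear hyperplane $a_i^\perp$. Each $L_m$ is free, and its generator is unique up to a scalar, hence homogeneous. So $P$ is trivialized by a frame with $\deg\chi^m=\langle m,\gamma\rangle$ for some $\gamma\in N$.

Now $\beta=\omega-\Omega_\chi$ is a polynomial 2-form on $\mathfrak t^*$ of weight $\ell$. A nonzero homogeneous polynomial 2-form has weight at least $2\ell$. Hence $\beta=0$. By (3), $X=Y(\mathbf a)$, where $\mathbf a$ contains $k_i$ copies of $a_i$.

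The generator of $R_m$ has degree
$$\langle m,\gamma\rangle-\ell\min_{Z(\mathbf a)}m=\max_{\gamma-\ell Z(\mathbf a)}m.\tag{5}$$
This is positive for all $m\ne0$. So $0$ is an interior point of $\gamma-\ell Z(\mathbf a)$, and in particular $\mathbf a$ spans $N_{\mathbb R}$. ∎

## 4. Crepant models

### 4.1. Equivariance and charts

**Lemma 4.1.**

1. *Let $\pi:Y\to X$ be a crepant model of an affine MF variety. Then $\pi^*\omega$ is symplectic on $Y_{\rm reg}$, and the $T$-action lifts to $Y$ with moment map $\mu\circ\pi$.*
2. *Let $Y$ be an MF variety that is proper over an affine variety. Then $X=\operatorname{Spec}\mathbb C[Y]$ is an affine MF variety, and $Y\to X$ is a crepant model.*

*Proof.* (1) The form $\pi^*\omega$ is regular on $Y_{\rm reg}$ because $X$ has symplectic singularities. It is nondegenerate by crepancy.

So the Hamiltonian vector fields of the functions $\langle\mu\circ\pi,\xi\rangle$ are regular on $Y_{\rm reg}$. By normality they are derivations of $\mathcal O_Y$. They commute, and they lift the vector fields of the $T$-action on $X$. They have local flows on $Y^{\rm an}$ [Ka]. These flows are complete, because the flows on $X$ are complete and $\pi$ is proper.

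We obtain a holomorphic action of the additive group $\mathfrak t$. It factors through $T$, since it does so generically. The graph of the resulting map $T\times Y\to Y$ is the closure of the graph of the rational action, so it is algebraic. Hence the action is algebraic.

(2) The ring $\mathbb C[Y]$ is normal and finitely generated, and $Y\to X$ is proper and equivariant. The field $\mathbb C(Y)$ is generated by semi-invariants, so $Y\to X$ is birational by Lemma 3.1(3).

The map is therefore an isomorphism over the complement of a subset of codimension at least 2 in $X$. So $\omega$ extends to a symplectic form on $X_{\rm reg}$. The form $\omega^n$ trivializes both canonical divisors, which gives crepancy. ∎

Fix $X=X(S,\nu,D,P)$ and a crepant model $Y$. Call a box $c\subset Q_s$ a **chart of $Y$ at $s$** if, over some small neighbourhood of $s$, the birational map $X(c)\dashrightarrow Y$ is an open immersion. By Lemma 2.2, if $c$ is a chart then so is every $c^G$.

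**Lemma 4.2.** *Every orbit in $Y$ over $s$ equals $O(c)$ for exactly one chart $c$ at $s$. In particular, $Y$ is a variety, and $Y\to X$ is an isomorphism over $S\setminus D$.*

*Proof.* Let $y\in Y$ lie over $s$. We first find a chart containing $y$.

Suppose that $Y$ is a variety. Choose an invariant affine open set $U\ni y$, which is an affine MF variety. The map $U/\!/T\to S$ is birational. It is étale, because both sides are étale over $\mathfrak t^*$. So it is an open immersion. After restricting to a small neighbourhood of $s$, we may assume that $U/\!/T=S$. Let $\chi$ trivialize $P$.

Let $E$ be an invariant prime divisor of $U$, lying over $\Delta$. The functions $r_m^{Q_s}$ are regular on $U$. Apply Proposition 3.2(1) to them.

- If $\Delta$ is not one of the $D_i$, then $\langle m,u_E\rangle\geq0$ for all $m$. So $u_E=0$.
- If $\Delta=D_i$, then $\langle m,u_E\rangle\ge k_i\min(0,\langle m,a_i\rangle)$ for all $m$. So $u_E=j_Ea_i$ with $0\le j_E\le k_i$, and $j_E$ is an integer because $a_i$ is primitive.

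Let $c_i$ be the convex hull of the integers $j_E$ for $E$ over $D_i$. By normality, the weight $m$ part of $\mathbb C[U]$ is $\mathbb C[S]r_m^c$. Thus $U=X(c)$.

Now let $Y$ be an algebraic space. Choose an equivariant étale map $(U,y')\to(Y,y)$ with $U$ affine and connected [AHR]. Again $U$ is an affine MF variety, and $S'=U/\!/T\to S$ is étale. After shrinking, we may assume that $S$ is small at $s$, that $S'$ is small at the image of $y'$ for the pulled-back datum, and that $S'\to S$ is surjective.

The computation above gives $U=X(c)\times_SS'$ for a box $c\subset Q_s$. The two maps $U\times_{X(c)}U\to Y$ agree on a dense open set. They are therefore equal, since the source is reduced and $Y$ is separated. So $U\to Y$ descends to a map $X(c)\to Y$. This map is separated, étale and birational, hence an open immersion, and its image contains $y$.

In either case, Lemma 2.2 shows that $Ty=O(c^G)$ for some face $G$.

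For uniqueness, suppose that $O(c)=O(c')$ in $Y$, and work over a common small neighbourhood. The closed invariant subset $X(c)\setminus X(c')$ of $X(c)$ misses the closed orbit over $s$. So its image in $S$, which is closed, misses $s$. By symmetry, $X(c)=X(c')$ over a neighbourhood of $s$. Comparing the generators $r_m$ gives $c=c'$.

The charts cover $Y$, so $Y$ is a variety. Over a point outside $D$ there is only one box, and it gives $X$ itself. ∎

### 4.2. The tilings of a model

Put
$$\mathcal T_s(Y)=\{F(c): c\text{ is a chart of }Y\text{ at }s\}.$$

**Lemma 4.3.** *The set $\mathcal T_s(Y)$ is a tiling of $Z_s$, and distinct charts give distinct tiles.*

*Proof.* Take $S$ small at $s$, so that $P=T\times S$. Choose $v\in\mathfrak t^*$ with $\langle v,a_i\rangle\ne0$ for all $i\in I_s$. Given $\eta\in N_{\mathbb Q}$, choose an integer $d\ge1$ with $d\eta\in N$.

Since $\nu$ is étale, the formal arc $\nu(s)+\tau^dv$ lifts to an arc $g(\tau)$ in $S$ through $s$. Each $f_i$ has order $d$ along it. Consider the $\mathbb C((\tau))$-point
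$$x_\eta=(\tau^{d\eta},g(\tau))\quad\text{of}\quad T\times(S\setminus D).$$
For every box $c$,
$$\operatorname{ord}_\tau r_m^c(x_\eta)=d\Big(\langle m,\eta\rangle-\min_{F(c)}m\Big).$$
So $x_\eta$ has a limit in $X(c)$ exactly when $\eta\in F(c)$. By Lemma 2.2, this limit lies in $O(c)$ exactly when $\eta$ lies in the relative interior of $F(c)$.

Let $\eta\in Z_s$ be rational. Then $x_\eta$ has a limit in $X=X(Q_s)$. By properness it has a unique limit in $Y$. By Lemma 4.2, there is therefore exactly one chart $c$ such that $\eta$ lies in the relative interior of $F(c)$.

The $F(c)$ are finitely many rational polytopes contained in $Z_s$. It follows that they cover $Z_s$ and have pairwise disjoint relative interiors. The family is also closed under taking faces.

A nonempty intersection of two members is thus a convex union of common faces. The common face whose relative interior contains a relative interior point of the intersection is then the whole intersection. So the family is a polyhedral complex. ∎

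The projection $p:Q_s\to Z_s$ is usually not injective, so a single tile need not determine its box. The whole tiling does.

**Lemma 4.4.** *The tiling $\mathcal T_s(Y)$ determines the charts of $Y$ at $s$. Hence the family $(\mathcal T_s(Y))_{s\in S}$ determines the model $Y$.*

*Proof.* The chart of a vertex $v$ of the tiling is a single point $\hat v\in Q_s$. If $v$ is a vertex of $Z_s$, then $\hat v$ is its unique preimage in $Q_s$.

Since the $a_i$ are pairwise non-parallel, the chart of an edge $[v,v']$ has exactly one factor $c_i$ that is not a point. The index $i$ is determined by the direction of the edge. The endpoints of this chart are $\hat v$ and $\hat v'$. So if $v'-v=ja_i$, then $\hat v'-\hat v$ is $j$ times the $i$-th coordinate vector.

The 1-skeleton of the tiling is connected, so all the points $\hat v$ are determined. The chart of any tile is the smallest box containing the points $\hat v$ of its vertices, because opposite vertices of $F(c)$ lift to opposite corners of $c$.

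Finally, suppose that two models have the same charts at every $s$. By Lemma 4.2, the birational map between them and its inverse are both defined everywhere. ∎

**Lemma 4.5.** *The family $(\mathcal T_s(Y))$ is a compatible system.*

*Proof.* For each $s$, choose a small neighbourhood $V_s$ over which all charts at $s$ are open immersions, and which meets only flats containing $s$.

First let $s'\in V_s$, and let $G=Z_{s'}+v$ be a face of $Z_s$. On $Q_s\cap p^{-1}(G)$, the coordinates indexed by $I_s\setminus I_{s'}$ are constant, and their contribution to $p$ is $v$.

Let $c$ be a chart at $s$ with $F(c)\subset G$, and let $c'$ be its projection to $\mathbb R^{I_{s'}}$. The functions $f_i$ with $i\notin I_{s'}$ are units near $s'$. So $c'$ is a chart at $s'$, and $F(c')=F(c)-v$. These tiles form a subcomplex of $\mathcal T_{s'}(Y)$ that covers $Z_{s'}$. They are therefore all of $\mathcal T_{s'}(Y)$.

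Now suppose only that $s\in W(s')$. Since $W(s')$ is irreducible, there is a point $s''\in W(s')\cap V_s\cap V_{s'}$. Then $I_{s''}=I_{s'}$. Apply the first case to the pairs $(s',s'')$ and $(s,s'')$. ∎

### 4.3. Existence

Arbo and Proudfoot use zonotopes of the form $\eta+\sum[-1,1]v_e$ with $\eta,v_e\in N$. Call these *AP zonotopes*. For $\gamma\in N$, the map $x\mapsto\gamma-2x$ takes a tiling $\mathcal T$ in our sense to a tiling $\gamma-2\mathcal T$ by AP zonotopes.

**Existence theorem** ([AP, §§3–5]).

- *To each AP zonotope $F'$ is attached an affine Poisson $T\times\mathbb C^*$-variety $Y(F')$. Its ring of $T$-invariants is $\mathbb C[\mathfrak t^*]$, and the least degree of a function of weight $m$ is $\max_{F'}m$.*
- *If $\mathbf a$ is primitive and spanning and $Z'=\gamma-2Z(\mathbf a)$, then $Y(Z')$ is $Y(\mathbf a)$, graded by $\deg\mu=2$ and $\deg\chi^m=\langle m,\gamma\rangle$.*
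- *Suppose that $0$ is interior to $Z'$, and let $\mathcal T'$ be a tiling of $Z'$ by AP zonotopes. Then the varieties $Y(F')$, for $F'\in\mathcal T'$, glue to a $T$-hypertoric variety $Y(\mathcal T')$. It has a proper, birational, equivariant Poisson morphism to $Y(Z')$.*

The statements about invariants and degrees are read off from their definition by the computation of §2.2. The opposite sign convention for $\omega$ is absorbed by the action of $\sqrt{-1}\in\mathbb C^*$.

**Lemma 4.6.** *Let $\mathbf a$ be a spanning family of positive primitive vectors, and let $\gamma\in N$ be interior to $2Z(\mathbf a)$, for example $\gamma=\sum a_e$. For every tiling $\mathcal T$ of $Z(\mathbf a)$, the crepant model $Y(\gamma-2\mathcal T)$ of $Y(\mathbf a)$ has tiling $\mathcal T$ at $0\in\mathfrak t^*$.*

*Proof.* The morphism is crepant because it identifies the symplectic forms.

For $F'\in\gamma-2\mathcal T$, the invariant affine open set $Y(F')$ has quotient $\mathfrak t^*$, which is small at $0$. By the proof of Lemma 4.2, $Y(F')=X(c)$ for a chart $c$ at $0$. Comparing least degrees in each weight gives
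$$\max_{F'}m=\deg r_m^c=\langle m,\gamma\rangle-2\min_{F(c)}m\qquad\text{for all } m\in M.$$
Hence $F'=\gamma-2F(c)$. So the tiling of the model at $0$ contains $\mathcal T$, and therefore equals $\mathcal T$. ∎

**Proof of Theorem C, first sentence and part (1).** The first sentence, and the fact that models are varieties, follow from Lemmas 4.1 and 4.2. By Lemmas 4.3–4.5, the assignment $Y\mapsto(\mathcal T_s(Y))$ is an injection from models to compatible systems.

Let $(\mathcal T_s)$ be a compatible system. For each $s$, take a small neighbourhood $V_s$ that meets only flats containing $s$. By Lemma 2.1, $X|_{V_s}$ is an étale base change of $Y(\mathbf a)\times T^*T''$, with $Z(\mathbf a)=Z_s$. Pulling back the model of Lemma 4.6 gives a crepant model $Y^s$ of $X|_{V_s}$ whose tiling at $s$ is $\mathcal T_s$. If $I_s=\emptyset$, take $Y^s=X|_{V_s}$.

Both the given system and the system of $Y^s$ are compatible. Hence $\mathcal T_{s'}(Y^s)=\mathcal T_{s'}$ for all $s'\in V_s$. By Lemma 4.4, the models $Y^s$ agree over the overlaps, through their canonical birational identifications. They therefore glue. The result is a crepant model with the prescribed tilings, since properness and crepancy are local on $X$. ∎

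**Proof of Theorem A(2).** Let $Y$ be $T$-hypertoric. By Lemma 4.1(2), it is a crepant model of $X=\operatorname{Spec}\mathbb C[Y]$, which is an affine conical MF variety of weight 2.

By the proof of Theorem A(1), in particular (5), we have $X=Y(\gamma-2Z(\mathbf a))$ as Poisson $T\times\mathbb C^*$-varieties, and $0$ is interior to $\gamma-2Z(\mathbf a)$.

Let $\mathcal T=\mathcal T_0(Y)$. By Lemma 4.6, the models $Y$ and $Y(\gamma-2\mathcal T)$ have the same tiling at $0$. Every flat contains $0$, so by Lemma 4.5 they have the same tiling at every point. By Lemma 4.4 they are isomorphic over $X$.

This isomorphism is $T\times\mathbb C^*$-equivariant and Poisson on a dense open set, hence everywhere. ∎

## 5. Singularities of the models

**Proof of Theorem C(2).** The properties in question are Zariski local, so we work in a chart $X(c)$ at $s$. As in Lemma 2.1, change the frame so that $c_i=[0,l_i]$. Put $J=\{i:l_i>0\}$.

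*Q-factoriality.* Over $S\setminus\bigcup_{j\in J}D_j$, the chart is a trivial $T$-torsor. Apply Lemma 2.2 at a general point of $D_j$, for $j\in J$. It shows that exactly two prime divisors $E_j^0$ and $E_j^1$ lie over $D_j$, one for each endpoint of $c_j$. Moreover,
$$\operatorname{div}f_j=E_j^0+E_j^1,\qquad\operatorname{div}\chi^m=\sum_{j\in J}l_j\langle m,a_j\rangle E_j^1.$$
So the class group is generated by the $E_j^1$ and by Cartier divisors pulled back from $S$.

If the $a_j$ with $j\in J$ are linearly independent, then a multiple of each $E_j^1$ is principal. Hence $X(c)$ is $\mathbb Q$-factorial.

Conversely, suppose that $dE_j^1$ is Cartier for some $d>0$. Its ideal is generated by semi-invariants. One of them, say $g\chi^m$, generates it at a chosen point of $O(c)$. Every $E_i^0$ and $E_i^1$ contains $O(c)$, since it is closed, is invariant, and maps onto $D_i\ni s$.

So $g\chi^m$ has order $d$ along $E_j^1$ and order $0$ along all the other $E_i^0$ and $E_i^1$. The divisors $E_i^0$ give $\operatorname{ord}_{D_i}g=0$ for all $i\in J$. The divisors $E_i^1$ then give $\langle m,a_j\rangle\neq0$, and $\langle m,a_i\rangle=0$ for $i\in J\setminus\{j\}$. If this holds for every $j\in J$, the $a_j$ are linearly independent.

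Since the $a_j$ are pairwise non-parallel, they are independent exactly when $F(c)$ is a parallelepiped.

*Terminality.* The chart of a vertex is smooth. By Lemma 2.1, the chart of an edge of lattice length $l$ is étale over
$$\{xy=f^l\}\times T^*(\mathbb C^*)^{n-1},$$
and its closed orbit over $s$ maps into $\{x=y=f=0\}$. It is smooth if $l=1$, and singular in codimension 2 if $l>1$.

The orbits attached to tiles of dimension at least 2 have dimension at most $n-2$. They lie over intersections of at least two walls, and there are finitely many in each fibre. Their union therefore has dimension at most $2n-4$.

So the singular locus of $Y$ has codimension at least 4 exactly when all edges are primitive. By [N0], this is equivalent to terminality.

*Quotient singularities and smoothness.* Suppose that $Y$ is $\mathbb Q$-factorial and terminal. Then in each chart the $a_j$, for $j\in J$, are independent and all $l_j=1$. By Lemma 2.1, $X(c)$ is étale over
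$$(\mathbb C^{2|J|}/\Gamma)\times T^*T'',\qquad\Gamma=\ker\big((\mathbb C^*)^J\to T'\big),$$
and $O(c)$ maps to the origin of the first factor.

The group $\Gamma$ is finite abelian. Its order is the index of $\sum_{j\in J}\mathbb Za_j$ in its saturation. It acts faithfully and symplectically, so it contains no pseudoreflections. Hence $X(c)$ is smooth exactly when $\Gamma$ is trivial, that is, when $F(c)$ is a cube.

Smooth varieties are $\mathbb Q$-factorial and terminal, and cubes are parallelepipeds with primitive edges. This proves the smoothness criterion in both directions. ∎

**Proof of Theorem C(3).** If $X$ has a proper crepant resolution, then by part (2) every $Z_s$ has a tiling by cubes. So every family $(a_i)_{i\in I_s}$ is unimodular.

If these families are unimodular, then every tile $F(c)$ that is a parallelepiped with primitive edges is a cube. So every $\mathbb Q$-factorial terminal model is smooth.

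If every such model is smooth, then the projective one given by [BCHM] is a projective crepant resolution. A projective resolution is proper. ∎

**Proof of Corollary D.** By §2.2, $Y(\mathbf b)\cong Y(\mathbf a)$, where $\mathbf a$ is $\mathbf b^\sharp$ with all vectors made positive. The zonotope $Z(\mathbf b)$ is a lattice translate of $Z(\mathbf a)=Z_0$.

Every flat contains $0$, so a model is determined by its tiling at $0$, by Lemmas 4.4 and 4.5. Every tiling of $Z_0$ occurs, by Lemma 4.6. The tiles at any other point are translates of tiles at $0$. The remaining assertions now follow from Theorem C(2) and (3). ∎
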